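\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Spin}{\mathit{Spin}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\AII}{\mathrm{AII}}
\newcommand{\bDiff}{\widetilde{\mathrm{Diff}}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Classification of simply connected compact\\[4pt]
symmetric spaces up to diffeomorphism}

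\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.} In 1968, Scheerer proved that homotopy equivalent simply connected compact Lie groups are isomorphic. We solve the corresponding problem for all simply connected compact symmetric spaces. The answer involves a new exceptional diffeomorphism: the Grassmannian of oriented $3$-planes in $\R^8$, although irreducible, is diffeomorphic to $S^7\times G_2/SO(4)$. This splitting and the classical one of $\Spin(8)$ as $S^7\times\Spin(7)$ account for every coincidence of homotopy types. In particular, homotopy equivalent simply connected compact symmetric spaces are diffeomorphic. We also obtain a symmetric space of a simple Lie group whose symmetric metric does not have the largest possible isometry group.
\end{quote}
}

\section{Introduction and Background}

Our purpose is to determine how much of the structure of a simply connected compact symmetric space can be recovered from its topology.

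Let $M$ be such a space. It is a Riemannian product of irreducible symmetric spaces, and each factor is, up to scale, an entry in Cartan's list \cite[Chapter X]{Hel}. The problem is to decide when two lists of factors give diffeomorphic, or homotopy equivalent, manifolds. One coincidence is classical: since $S^7$ is parallelizable, there is a diffeomorphism
\begin{equation}\label{eq:spin}
\Spin(8)\cong S^7\times \Spin(7).
\end{equation}
We find a second one. Write $\Gr_{p,q}$ for the Grassmannian of oriented $p$-planes in $\R^{p+q}$. Then
\begin{equation}\label{eq:gr}
\Gr_{3,5}\cong S^7\times G_2/SO(4).
\end{equation}
We then prove that there are no others. Two simply connected compact symmetric spaces are homotopy equivalent exactly when their lists of factors differ by substitutions of the form \eqref{eq:spin} and \eqref{eq:gr}.

For Lie groups, the problem was solved by Baum and Browder \cite{BB} in the simple case and by Scheerer \cite{Sch} in the simply connected case. Toda \cite{Tod} showed that the homotopy groups alone suffice. For other symmetric spaces, the real cohomology rings \cite{Bor,Tak} and many $p$-local decompositions of the loop spaces \cite{KOT} are known. These do not separate the spaces. For instance, $\Gr_{2a+1,2b+1}$ always has the real cohomology ring of the product of a quaternionic Grassmannian and a sphere. To our knowledge, neither the diffeomorphism \eqref{eq:gr} nor the classification has been obtained before.

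The splitting \eqref{eq:gr} also bears on a question studied by W.-Y.~Hsiang \cite{Hsi}: does the natural metric on a homogeneous space have the largest isometry group among all Riemannian metrics? Hsiang proved this for a family of Stiefel manifolds $SO(n)/SO(n-2)$. It fails for the group manifold $\Spin(8)$, by \eqref{eq:spin}. Our result shows that it fails even for a symmetric space of a simple group.

Section~\ref{se:split} contains the proof of \eqref{eq:gr}, and Section~\ref{se:class} states the classification. In Section~\ref{se:low} we use the cohomology ring to recover the factors with real cohomology in degree $2$ or $4$. In Section~\ref{se:rest} we count the remaining factors by means of additive homotopy invariants. Section~\ref{se:ex} gives examples.

\section{The splitting theorem for $\Gr_{3,5}$}\label{se:split}

We identify $\R^8$ with the octonions $\OO=\HH\oplus\HH$, where
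\[
(a,b)(c,d)=(ac-\bar d b,\ da+b\bar c),\qquad \overline{(a,b)}=(\bar a,-b).
\]
We use the following facts from \cite[Chapter IV]{HL}. There is an alternating triple cross product on $\OO$, given on orthonormal vectors by $x\times y\times z=x(\bar y z)$. It defines a smooth map
\[
\pi:\Gr_{3,5}\to S^7,\qquad x\wedge y\wedge z\mapsto x\times y\times z .
\]
This map is equivariant for a subgroup $\Spin(7)\subset SO(8)$, which acts transitively on $S^7$ with stabilizer $G_2$ at $1$. The fiber $F:=\pi^{-1}(1)$ is the space $G_2/SO(4)$ of associative $3$-planes. Thus $\pi$ is the smooth fiber bundle
\begin{equation}\label{eq:bundle}
\Gr_{3,5}=\Spin(7)\times_{G_2}F\longrightarrow S^7 .
\end{equation}
This fibration is well known; see \cite{ZS} for its use in computing homology.

\begin{theorem}\label{th:split}
The manifold $\Gr_{3,5}$ is diffeomorphic to $S^7\times G_2/SO(4)$.
\end{theorem}

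We begin with an explicit homotopy equivalence. Left multiplication by a unit octonion lies in $SO(8)$, so it acts on oriented $3$-planes.

\begin{lemma}\label{le:heq}
The map $h:S^7\times F\to\Gr_{3,5}$ given by $h(v,P)=vP$ is a homotopy equivalence. The bundle \eqref{eq:bundle} is fiber homotopy trivial.
\end{lemma}

\begin{proof}
The plane $P_0=i\wedge j\wedge k$ lies in $F$. Put $s(v)=vP_0$. We claim that $\pi\circ s$ has degree one.

Let $v=(a,b)$. For an imaginary quaternion $q$ we have $vq=(aq,-bq)$. Hence
\[
\overline{(vj)}\,(vk)=(-j\bar a,\ bj)(ak,\ -bk)=\big((|b|^2-|a|^2)i,\ -2bi\bar a\big).
\]
Multiplying on the left by $vi=(ai,-bi)$ gives
\[
\pi(s(v))=\big((|a|^2-3|b|^2)a,\ (3|a|^2-|b|^2)b\big).
\]
Define $\Psi:\R\times S^3\times S^3\to S^7$ by $\Psi(\theta,p,q)=(p\cos\theta,q\sin\theta)$. The last formula says that $\pi\circ s$ sends $\Psi(\theta,p,q)$ to $\Psi(3\theta,p,q)$. The volume form of $S^7$ pulls back under $\Psi$ to a constant multiple of $\sin^3(2\theta)\,d\theta\wedge\mathrm{vol}_{S^3\times S^3}$. Therefore
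\[
\deg(\pi\circ s)=\int_0^{3\pi/2}\sin^3 2\theta\,d\theta\ \Big/\int_0^{\pi/2}\sin^3 2\theta\,d\theta=1 .
\]

So $s$ splits the homotopy exact sequence of \eqref{eq:bundle}. Since $h$ restricts to $s$ on $S^7\times\{P_0\}$ and to the inclusion of the fiber on $\{1\}\times F$, it induces isomorphisms on all homotopy groups.

Let $r:\Gr_{3,5}\to F$ be a homotopy inverse of $h$ followed by the projection. Then $(\pi,r):\Gr_{3,5}\to S^7\times F$ is a map over $S^7$ and a homotopy equivalence on fibers. It is therefore a fiber homotopy equivalence.
\end{proof}

To pass to a diffeomorphism, we use two exact sequences from surgery theory; see \cite[Chapters 10 and 17A]{Wal} and \cite{BM}. They apply because $F$ is a closed simply connected $8$-manifold. Let $\mathrm{hAut}(F)$ be its monoid of homotopy equivalences and $\bDiff(F)$ its block diffeomorphism group. The group $\pi_6\bDiff(F)$ consists of the pseudo-isotopy classes of diffeomorphisms of $F\times D^6$ that are the identity near the boundary. Let $\mathcal S$ be the smooth structure group of $F\times D^7$ relative to the boundary. Then there are exact sequences of abelian groups
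\begin{gather}
\mathcal S\longrightarrow\pi_6\bDiff(F)\longrightarrow\pi_6\mathrm{hAut}(F),\label{eq:block}\\
L_{16}(\Z)\longrightarrow\mathcal S\longrightarrow[\Sigma^7F_+,G/O].\label{eq:surgery}
\end{gather}
The first map in \eqref{eq:surgery} is given by connected sum with homotopy spheres. It factors through $bP_{16}$, which has order $8128=2^6\cdot127$ \cite{KM}.

\begin{proof}[Proof of Theorem~\ref{th:split}]
We first show that $\mathcal S$ is finite of order prime to $3$. The group $[\Sigma^7F_+,G/O]$ has a finite filtration whose quotients are subquotients of the finitely generated groups $H^j(F;\pi_{j+7}(G/O))$. The cohomology $H^*(F;\Z_{(3)})$ is free and concentrated in degrees $0$, $4$ and $8$ \cite{BH}. For $n=7,11,15$, the group $\pi_n(G/O)$ is the cokernel of the stable $J$-homomorphism, which is $0$, $0$, $\Z/2$ respectively \cite{KM}. Hence $[\Sigma^7F_+,G/O]$ is finite of order prime to $3$, and by \eqref{eq:surgery} so is $\mathcal S$.

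The bundle \eqref{eq:bundle} has a clutching function $c:S^6\to G_2$, which we take to be $1$ outside a disc. Let $\alpha\in\pi_6\bDiff(F)$ be the image of its class. Since $\pi_6(G_2)\cong\Z/3$ \cite{Mim}, we have $3\alpha=0$. By Lemma~\ref{le:heq}, the image of $\alpha$ in $\pi_6\mathrm{hAut}(F)$ is zero. So $\alpha$ comes from $\mathcal S$ by \eqref{eq:block}, and its order is prime to $3$. We conclude that $\alpha=0$.

Thus the diffeomorphism $\gamma(u,P)=(u,c(u)P)$ of $S^6\times F$ is pseudo-isotopic to the identity. Placing a pseudo-isotopy in a collar extends $\gamma$ to a diffeomorphism of $D^7\times F$. Therefore
\[
\Gr_{3,5}=(D^7\times F)\cup_\gamma(D^7\times F)\cong(D^7\times F)\cup_{\mathrm{id}}(D^7\times F)=S^7\times F.\qedhere
\]
\end{proof}

\section{The classification theorem}\label{se:class}

From now on, irreducible symmetric spaces are compact and simply connected, and are considered up to homothety.

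\begin{definition}
Let $M$ be a simply connected compact symmetric space. List its irreducible factors with multiplicity. Replace each $\Spin(8)$ by the pair $S^7$, $\Spin(7)$, and each $\Gr_{3,5}$ by the pair $S^7$, $G_2/SO(4)$. The resulting unordered list is the {\em reduced list} of $M$.
\end{definition}

\begin{theorem}\label{th:main}
For simply connected compact symmetric spaces $M$ and $N$, the following are equivalent:
\begin{enumerate}
\item $M$ and $N$ are homotopy equivalent;
\item $M$ and $N$ are diffeomorphic;
\item $M$ and $N$ have the same reduced list.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{th:main} is related to earlier work as follows.
\begin{enumerate}
\item[A.] When $M$ and $N$ are groups, it is equivalent to Scheerer's theorem \cite{Sch}. We do not give a new proof of that case. Our last step uses Toda's refinement \cite{Tod} (see also \cite{Boe}): {\em simply connected compact Lie groups with isomorphic homotopy groups in every degree are isomorphic.}
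\item[B.] Wolf \cite{Wol} determined the compact symmetric spaces with the real cohomology of a sphere, without assuming simple connectivity. We treat only simply connected spaces.
\item[C.] The theorem is a unique factorization statement. General results of this kind hold after localization, for rational homotopy types with positive weights \cite{BD} and for $p$-local finite $H$-spaces \cite{Wil}. We do not use them, but the counting of retracts in Section~\ref{se:rest} is in the same Krull--Schmidt spirit.
\end{enumerate}
\end{remark}

We write $\Gr^\C_{a,b}$ and $\Gr^\HH_{a,b}$ for the complex and quaternionic Grassmannians, and set $\AI(n)=SU(n)/SO(n)$ and $\AII(n)=SU(2n)/Sp(n)$. The exceptional spaces other than $F=G_2/SO(4)$ carry their Cartan labels. Cartan's list falls into three classes, according to the Betti numbers $b_2$ and $b_4$.

\begin{description}
\item[Class I] ($b_2>0$). The Hermitian spaces: $\Gr^\C_{a,b}$; the quadrics $\Gr_{2,n}$ for $n=3$ and $n\ge5$; $Sp(n)/U(n)$ for $n\ge3$; $SO(2n+2)/U(n+1)$ for $n\ge4$; EIII and EVII.
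\item[Class II] ($b_2=0$, $b_4>0$). The spaces $\Gr^\HH_{a,b}$; $\Gr_{p,q}$ for $p,q\ge3$; and the exceptional quaternion-K\"ahler spaces $F$, FI, EII, EVI and EIX.
\item[Class III] ($b_2=b_4=0$). The simple groups; $S^n$ for $n\ge5$; $\AI(n)$ for $n=3$ and $n\ge5$; $\AII(n)$ for $n\ge3$; EI, EIV, EV, EVIII and FII.
\end{description}
Note that $S^2=\Gr^\C_{1,1}$, $S^3=SU(2)$, $S^4=\Gr^\HH_{1,1}$, $S^5=\AII(2)$ and $\AI(4)=\Gr_{3,3}$.

In the next two sections, $M$ and $N$ are homotopy equivalent products of irreducible spaces, and neither has a factor $\Spin(8)$ or $\Gr_{3,5}$. For irreducible $X$, let $\nu(X)$ be the multiplicity of $X$ in $M$ minus its multiplicity in $N$. We must prove that $\nu=0$.

\section{Factors with cohomology in degree two or four}\label{se:low}

\begin{proposition}\label{pr:low}
We have $\nu(X)=0$ for all $X$ in Classes I and II, except possibly for $S^4$ and $\AI(4)$.
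\end{proposition}

Write $A(X)=H^*(X;\R)$. This algebra contains the lattice of integral classes, and elements of $\pi_q(X)$ define {\em spherical} functionals on $A^q(X)$. We call an isomorphism of such graded algebras {\em marked} if it preserves the lattices and the sets of spherical functionals. A homotopy equivalence induces a marked isomorphism.

For $x$ of positive even degree, let $\hgt(x)$ be the largest $h\geq 0$ with $x^h\ne0$. The binomial theorem gives $\hgt(y+z)\le\hgt(y)+\hgt(z)$, with equality when $y$ and $z$ come from the two different factors of a product. We say that $X$ is {\em $q$-simple} if the inequality is strict for all non-zero $y,z\in A^q(X)$. This is automatic when $\dim A^q(X)\le1$.

\begin{lemma}\label{le:perm}
Let $q$ be even, and let $X=\prod X_i$ and $Y=\prod Y_j$ be products of $q$-simple closed manifolds. Assume that $A^q(X)=\bigoplus A^q(X_i)$ and $A^q(Y)=\bigoplus A^q(Y_j)$. Then any graded algebra isomorphism $A(X)\to A(Y)$ induces a bijection between the non-zero subspaces $A^q(X_i)$ and the non-zero subspaces $A^q(Y_j)$.
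\end{lemma}

\begin{proof}
We claim that a non-zero $x\in A^q(X)$ lies outside $\bigcup A^q(X_i)$ if and only if $x=y+z$ with $y,z\neq0$ and $\hgt(x)=\hgt(y)+\hgt(z)$. If $x$ has at least two non-zero components, take $y$ to be one of them. Conversely, suppose $x\in A^q(X_1)$ has such a decomposition. Write $y=y_1+w$ and $z=z_1-w$, with $y_1,z_1\in A^q(X_1)$ and $w$ coming from the other factors. Then
\[
\hgt(y)+\hgt(z)=\hgt(y_1)+\hgt(z_1)+2\hgt(w)\ge\hgt(x)+2\hgt(w).
\]
So $w=0$, which contradicts the $q$-simplicity of $X_1$.

The union $\bigcup A^q(X_i)$ is therefore determined by the algebra. Its maximal linear subspaces are the non-zero $A^q(X_i)$.
\end{proof}

Suppose now that $\dim A^q(X_i)=1$. Let $x$ generate the lattice in this line, put $h=\hgt(x)$, and let $\bar A$ be the quotient of $A=A(X)$ by the annihilator of $x^h$. We attach the following data to the line:
\begin{enumerate}
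\item[(a)] the Poincar\'e polynomial of $A$ divided by that of $\bar A$;
\item[(b)] the largest integer dividing $x^h$ in the lattice;
\item[(c)] whether $A\to\bar A$ has a section as a map of graded algebras;
\item[(d)] the minimal number of algebra generators of $A$, minus that of $\bar A$;
\item[(e)] whether some spherical functional is odd on $x$.
\end{enumerate}
Marked isomorphisms preserve these data. Moreover, they can be computed in $X_i$ alone. Indeed, if $X=X_i\times X'$, then $\bar A=\bar A_i\otimes A(X')$, where $\bar A_i$ is the corresponding quotient of $A(X_i)$. This settles (a) and (d), while (b) and (e) are clear. For (c), a section for $X_i$ gives one for $X$ by tensoring. A section for $X$ gives one for $X_i$ as the composite $\bar A_i\to\bar A\to A\to A(X_i)$.

To record (a), we write
\[
(d_1,\dots,d_r;\ e_1,\dots,e_r)\quad\text{for}\quad\prod_{i}\frac{1-t^{e_i}}{1-t^{d_i}} .
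\]
In every case below no $d_i$ equals an $e_j$, so the function determines both lists. When $G$ and $K$ have equal rank, the Poincar\'e polynomial of $G/K$ has this form: the $d_i$ and $e_i$ are the degrees of the generators of $H^*(BK;\R)$ and $H^*(BG;\R)$, with common entries cancelled \cite{Bor}.

We also need the cohomology of real Grassmannians \cite{Bor,Tak}. Let
\[
P=\R[p_1,\dots,p_a,p'_1,\dots,p'_b]\big/\big((1+p_1+\dots+p_a)(1+p'_1+\dots+p'_b)=1\big),
\]
with $p_i$ and $p_i'$ in degree $4i$. This is $A(\Gr^\HH_{a,b})$, and it is $A(\Gr^\C_{a,b})$ with degrees doubled. In particular, $p_1^{ab}$ spans its top degree. Then
\begin{align}
A(\Gr_{2a+1,2b+1})&=P\otimes\Lambda(z),\qquad \deg z=2a+2b+1,\label{eq:oo}\\
A(\Gr_{2a,2b+1})&=P[e]/(e^2-p_a),\label{eq:eo}\\
A(\Gr_{2a,2b})&=P[e,e']/(e^2-p_a,\ e'^2-p'_b,\ ee').\label{eq:ee}
\end{align}
Here $p_i,p_i',e,e'$ are the Pontryagin and Euler classes of the two tautological bundles. In \eqref{eq:ee}, $P$ is the subring fixed by the sign changes of $e$ and $e'$, and it contains the top degree.

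\begin{proof}[Proof of Proposition~\ref{pr:low}]
{\em Class I.} Each space in this class has $b_2=1$, so Lemma~\ref{le:perm} applies with $q=2$. It is enough to see that the data (a)--(e) determine the factor. Since $\pm x$ is a K\"ahler class, $x^h$ spans the top degree of the factor. Thus (a) is its Poincar\'e polynomial, and (b) is the degree of its minimal projective embedding. The polynomials are:
\[
\begin{array}{ll}
\Gr^\C_{a,b},\ a\le b & (2,4,\dots,2a;\ 2b+2,\dots,2a+2b)\\
\Gr_{2,2n-1},\ n\ge2 & (2;\ 4n)\\
\Gr_{2,2n},\ n\ge3 & (2,2n;\ 2n+2,4n)\\
Sp(n)/U(n),\ SO(2n+2)/U(n+1)\quad & (2i \text{ for odd } i\le n;\ 4i \text{ for } n/2<i\le n)\\
\mathrm{EIII} & (2,8;\ 18,24)\\
\mathrm{EVII} & (2,10,18;\ 20,28,36).
\end{array}
\]
There are two kinds of coincidence. The first is between $\C P^{2n-1}$ and $\Gr_{2,2n-1}$, which have degrees $1$ and $2$. The second is between $Sp(n)/U(n)$ and $SO(2n+2)/U(n+1)$ for $n\ge3$, where $SO(8)/U(4)=\Gr_{2,6}$. By the degree formula of \cite{BH}, these degrees have ratio $2^{n(n-1)/2}$. So $\nu$ vanishes on Class I.

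\medskip
{\em Removing Class I.} Write $M=M_1\times M'$, where $M_1$ is the product of the factors in Class I, and similarly $N=N_1\times N'$. If $x\in A^2(M)$ has the largest possible height $h$, then $x^h$ spans the top degree of $A(M_1)$. Its annihilator is the kernel of $A(M)\to A(M')$. The lattice of $M'$ is the image of that of $M$, and the spherical functionals of $M'$ are those of $M$ that vanish on this kernel. We therefore obtain a marked isomorphism $A(M')\cong A(N')$. Since $b_1=b_2=0$ for all remaining factors, $A^4(M')$ and $A^4(N')$ are the direct sums of the contributions of the factors.

\medskip
{\em Class II with $b_4>1$.} By \eqref{eq:oo}--\eqref{eq:ee} and the table below, these spaces are the $\Gr_{4,n}$ with $n\ge3$. We check that they are $4$-simple. Here $a=2$, and a class of degree $4$ has the form $x=\alpha p_1+\beta e+\gamma e'$, where the last term occurs only for $n=4$. By Pieri's rule, the monomials in $p_1,p_2$ of top degree in $P$ are positive multiples of $p_1^{2b}$. When $b=2$, the same is true of $p_1^2p'_2$ and $(p'_2)^2$.

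If $n=2b$, only monomials even in both $e$ and $e'$ contribute to $x^n$, and $ee'=0$. Hence $x^n\ne0$ for all $x\ne0$. If $n=2b+1$, then
\[
x^n=\beta e\sum_{i=0}^b\binom{n}{2i+1}\alpha^{2b-2i}\beta^{2i}\,p_1^{2b-2i}p_2^{\,i},
\]
which is non-zero when $\beta\ne0$; also $\hgt(p_1)=n-1$. In both cases every non-zero class has height $n-1$ or $n$. Since $2(n-1)>n$, the space is $4$-simple.

So Lemma~\ref{le:perm} applies to $M'$ and $N'$ with $q=4$. The factors $\Gr_{4,n}$ correspond to the subspaces of dimension greater than one, and $n$ is the largest height in the subspace. Thus $\nu(\Gr_{4,n})=0$.

\medskip
{\em Class II with $b_4=1$.} For $\Gr_{2a+1,2b+1}$ we have $\bar A=\Lambda(z)$. For $\Gr_{2a,2b+1}$ with $a\ge3$ we have $\bar A=\R[e]/(e^2)$. In both cases (a) is the Poincar\'e polynomial of $\Gr^\HH_{a,b}$. For all other spaces, $x^h$ spans the top degree; in the exceptional cases this holds because the top power of the quaternion-K\"ahler $4$-form is a volume form. Then (a) is the Poincar\'e polynomial:
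\[
\begin{array}{ll}
\Gr^\HH_{a,b},\ a\le b & (4,8,\dots,4a;\ 4b+4,\dots,4a+4b)\\
\Gr_{2a,2b},\ 3\le a\le b\quad & (4,8,\dots,4a-4,\,2a,\,2b;\ 4b,\dots,4a+4b-4,\,2a+2b)\\
F & (4;\ 12)\\
\mathrm{FI} & (4,8;\ 16,24)\\
\mathrm{EII} & (4,6,8;\ 16,18,24)\\
\mathrm{EVI} & (4,8,12;\ 24,28,36)\\
\mathrm{EIX} & (4,12,20;\ 40,48,60).
\end{array}
\]
In the second row, each list has $a+1\ge4$ entries, and at most one $d_i$ is as large as $4a$. This separates it from the other rows and determines $a$; the dimension then determines $b$. The last four rows differ from one another and from the first.

It remains to separate the spaces for which (a) is the polynomial of a given $\Gr^\HH_{m,n}$ with $m\le n$. They are
\[
\Gr^\HH_{m,n},\qquad \Gr_{2m+1,2n+1},\qquad \Gr_{2m,2n+1}\ (m\ge3),\qquad\Gr_{2n,2m+1}\ (n\ge3),
\]
with $F$ in place of the excluded $\Gr_{3,5}$ when $(m,n)=(1,2)$.

The section in (c) exists for the first two spaces and for $F$. It does not exist for the last two. Indeed, in \eqref{eq:eo} a lift of $e$ has the form $e+f$ with $f\in P$. Its square $p_a+f^2+2fe$ is non-zero, because $1,e$ is a $P$-basis and $p_a\ne0$.

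The algebra \eqref{eq:eo} is minimally generated by $e$ and the $p_i$ with $i\le\min(a-1,b)$. So (d) equals $\min(a-1,b)$. If $m<n$, this is $m-1$ for the third space and $m$ for the fourth. If $m=n$, these two spaces are the same.

Finally we use (e). For $\Gr^\HH_{m,n}$, the class $x$ takes the value $\pm1$ on $\HH P^1$. For $\Gr_{2m+1,2n+1}$ with $n\ge2$, the class $p_1$ takes the value $\pm1$ on $\C P^2\subset\Gr_{2,4}\subset\Gr_{2m+1,2n+1}$, so $x=\pm p_1$. But $p_1$ is even for every real vector bundle over $S^4$. By Lemma~\ref{le:heq}, the generator for $F$ is also even on spheres. This separates the first two spaces unless $m=n=1$, in which case they are $S^4$ and $\AI(4)$.
\end{proof}

\section{Additive invariants}\label{se:rest}

We call an integer-valued homotopy invariant $\iota$ {\em additive} if $\iota(X\times Y)=\iota(X)+\iota(Y)$. Each such invariant gives a relation
\begin{equation}\label{eq:add}
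\sum_X\nu(X)\,\iota(X)=0.
\end{equation}
The following invariants are additive:
\begin{itemize}
\item the order of vanishing of the real Poincar\'e polynomial at a given point;
\item the dimension of the space $Q^k$ of indecomposables of $H^*(X;\FF_2)$ in degree $k$, and the rank of $Sq^1:Q^k\to Q^{k+1}$;
\item the dimension $h_{k,p}(X)$ of the image of the Hurewicz map $\pi_k(X)\to H_k(X;\FF_p)$.
\end{itemize}
Note that $h_{k,p}(X)=0$ if $H^k(X;\FF_p)$ is spanned by products and by values of Steenrod operations of positive degree.

We need one more invariant. Let $Z$ be $(k-1)$-connected with $\pi_k(Z)\cong\Z$, where $k\geq2$. Let $U(X)\subset H_k(X;\FF_2)$ be spanned by the images of $H_k(Z;\FF_2)$ under all maps $Z\to X$. Let $V(X)\subset H^k(X;\FF_2)$ be spanned by the pullbacks of $H^k(Z;\FF_2)$ under all maps $X\to Z$. We define $\sigma_Z(X)$ to be the rank of the pairing between $U(X)$ and $V(X)$.

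The classes in $U$ are spherical, so $U(X\times Y)=U(X)\oplus U(Y)$. The restriction of $V(X\times Y)$ to $X\vee Y$ is $V(X)\oplus V(Y)$. Hence $\sigma_Z$ is additive. It is non-zero on $X$ exactly when some composite $Z\to X\to Z$ has odd degree on $H_k(Z)$. In particular, $\sigma_Z(Z)=1$, and $\sigma_Z(X)=0$ whenever $h_{k,2}(X)=0$.

We use the following classical computations; see \cite{Bor,Ara,MT}.
\begin{enumerate}
\item[(C1)] $H^*(\AI(n);\FF_2)=\Lambda(w_2,\dots,w_n)$. The $w_i$ are the Stiefel--Whitney classes of the canonical oriented $n$-plane bundle, whose complexification is trivial.
\item[(C2)] $H^*(\AII(n);\Z)=\Lambda(x_5,x_9,\dots,x_{4n-3})$, and these classes pull back to part of a system of exterior generators of $H^*(SU(2n);\Z)$.
\item[(C3)] $H^*(\mathrm{EIV};\Z)=\Lambda(x_9,x_{17})$, and $Sq^8x_9=x_{17}$ modulo $2$.
\item[(C4)] Let $G$ be a simply connected compact simple group. Then $H^*(G;\FF_2)$ is generated in odd degrees, $Q^5=Sq^2Q^3$, and $Q^9=Sq^4Q^5$. If $G\ne\Spin(8)$, then $H^7(G;\FF_3)=\mathcal P^1H^3(G;\FF_3)$.
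\end{enumerate}

\begin{lemma}\label{le:AII}
If $2\le m<n$, then $\sigma_{\AII(n)}(\AII(m))=0$.
\end{lemma}

\begin{proof}
Put $Z=\AII(n)$. A map $f:Z\to Z$ multiplies $x_{4i+1}$ by an integer $d_i$, modulo products. If $f$ factors through $\AII(m)$, then $d_{n-1}=0$ by (C2). It is therefore enough to show that all the $d_i$ have the same parity.

Let $g:\Sigma\C P^{2n-1}\to SU(2n)\to Z$ be the standard reflection map followed by the projection. Let $L$ be the Hopf bundle and $u=c_1(L)$. In cohomology, $g^*$ kills products and sends $x_{4i+1}$ to the suspension of $\pm u^{2i}$. Consider two subgroups of $\widetilde K^0(\C P^{2n-1})$: the image of $K^1(Z)$ under $g^*$, and the span of the classes $\xi_k=L^k+L^{-k}-2$. Both lie in the group $B$ of classes whose Chern character is even in $u$.

In both subgroups, each $u^{2i}$ with $1\le i\le n-1$ is the leading term of a Chern character. For the first, this holds because $H^*(Z;\Z)$ is torsion free. For the second, use $\xi_1^{\,i}$. Since leading terms of Chern characters are integral, both subgroups equal $B$.

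Choose $\xi\in K^1(Z)$ with $g^*\xi=\xi_1$, and write $g^*f^*\xi=\sum c_k\xi_k$ with $c_k\in\Z$. Comparing Chern characters gives $d_i=\sum c_kk^{2i}$. The parity of this number does not depend on $i\geq1$.
\end{proof}

\begin{proposition}\label{pr:rest}
We have $\nu(X)=0$ for every irreducible $X$ that is not a group.
\end{proposition}

\begin{proof}
By Proposition~\ref{pr:low}, only $S^4$, $\AI(4)$ and the spaces of Class III can contribute to \eqref{eq:add}. At each step we discard the spaces for which $\nu$ is already known to vanish.

\medskip
{\em Step 1: {\rm EVIII, EV, EI} and {\rm FII}.} The real Poincar\'e polynomials of these spaces are \cite{Bor,Tak}
\[
\begin{array}{ll}
\mathrm{EVIII}\quad & (8,12,16,20;\ 36,40,48,60)\\
\mathrm{EV} & (6,8,10,14;\ 20,24,28,36)\\
\mathrm{EI} & (1+t^8+t^{16})(1+t^9)(1+t^{17})\\
\mathrm{FII} & 1+t^8+t^{16}.
\end{array}
\]
Those of all the other remaining spaces are products of factors $1+t^k$, and so do not vanish at roots of unity of odd order. The orders of vanishing at primitive roots of order $15$, $9$ and $3$ give, in turn,
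\[
\nu(\mathrm{EVIII})=0,\qquad\nu(\mathrm{EV})=0,\qquad\nu(\mathrm{EI})+\nu(\mathrm{FII})=0.
\]

Now consider the additive invariant
\[
\iota(X)=\dim\big(\pi_2(X)\otimes\FF_2\big)-\dim\big(\operatorname{Tors}\pi_3(X)\otimes\FF_2\big).
\]
The space $\mathrm{EI}=E_6/(Sp(4)/{\pm1})$ has $\pi_2=\Z/2$. It has $\pi_3=0$, because the subgroup has Dynkin index one: the $27$-dimensional representation of $E_6$ restricts to $\Lambda^2_0\C^8$, and both have index $6$. So $\iota(\mathrm{EI})=1$. The space $\AI(n)$ has $\pi_2=\Z/2$, and its $\pi_3$ is $\Z/4$ for $n=3$ and $\Z/2$ for $n\ge4$. The other remaining spaces have $\pi_2=0$ and torsion free $\pi_3$. So $\iota$ vanishes on all of these, and $\nu(\mathrm{EI})=\nu(\mathrm{FII})=0$.

\medskip
{\em Step 2: even spheres and $\AI(n)$.} By (C1)--(C4), these are the only remaining spaces with mod $2$ indecomposables in even degrees. Let $m\ge2$. A real bundle over $S^{2m}$ with trivial complexification has $w_{2m}=0$. For $2m\ne4,8$, this holds for every bundle \cite{Mil}. For $2m=4,8$, the bundle is stably trivial, since $\widetilde{KO}(S^{2m})$ is torsion free. So (C1) gives $h_{2m,2}(\AI(n))=0$, and the invariant $h_{2m,2}$ shows that $\nu(S^{2m})=0$.

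Next we use $\dim Q^{2m}$ for $m\ge2$, and the rank of $Sq^1$ on $Q^{2m}$ for $m\ge1$. Since $Sq^1w_{2m}=w_{2m+1}$, they give
\[
\sum_{n\ge k}\nu(\AI(n))=0\qquad\text{for all }k\ge3 .
\]
Hence $\nu(\AI(n))=0$ for all $n$.

\medskip
{\em Step 3: $\AII(n)$, including $S^5=\AII(2)$.} The invariant $h_{5,2}$ vanishes on groups by (C4). It also vanishes on EIV and on the spheres other than $S^5$. So $\sigma_{\AII(n)}$ vanishes on these spaces. Suppose that $n$ is the largest integer with $\nu(\AII(n))\ne0$. By Lemma~\ref{le:AII}, the relation \eqref{eq:add} for $\sigma_{\AII(n)}$ reads $\nu(\AII(n))=0$, a contradiction.

\medskip
{\em Step 4: {\rm EIV}.} By (C4), $h_{9,2}$ vanishes on groups, and hence so does $\sigma_{\mathrm{EIV}}$. A self-map of EIV that factors through a sphere kills $Sq^8x_9$. By (C3), it has even degree on $H_9$. So $\sigma_{\mathrm{EIV}}$ vanishes on spheres too, and $\nu(\mathrm{EIV})=0$.

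\medskip
{\em Step 5: $S^k$ for odd $k\ge7$.} Let $G$ be a group, and suppose that $f:S^k\to G$ and $g:G\to S^k$ have a composite of odd degree $d$. The map $(u,v)\mapsto g(f(u)f(v))$ has bidegree $(d,d)$, so its Hopf construction has odd Hopf invariant. By Adams' theorem \cite{Ada}, $k$ is $1$, $3$ or $7$. For odd $k\ge9$, the invariant $\sigma_{S^k}$ therefore vanishes on groups, and $\nu(S^k)=0$.

Finally, (C4) shows that $h_{7,3}$ vanishes on every simple group except $\Spin(8)$, which occurs in neither $M$ nor $N$. Hence $\nu(S^7)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By \eqref{eq:spin} and Theorem~\ref{th:split}, each space is diffeomorphic to the product of the members of its reduced list. So (3) implies (2), which implies (1).

Assume (1), and replace $M$ and $N$ by the products of their reduced lists. By Proposition~\ref{pr:rest}, we can write $M=Y\times G$ and $N=Y\times G'$, where $G$ and $G'$ are simply connected compact Lie groups. For every $k$,
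\[
\pi_k(Y)\oplus\pi_k(G)\cong\pi_k(Y)\oplus\pi_k(G').
\]
These abelian groups are finitely generated, so $\pi_k(G)\cong\pi_k(G')$. Toda's theorem now gives $G\cong G'$, and (3) follows.
\end{proof}

\section{Examples}\label{se:ex}

\subsection{A more symmetric metric on $\Gr_{3,5}$}

The isometry group of the standard metric on $\Gr_{3,5}$ has the simple Lie algebra $\mathfrak{so}(8)$, of dimension $28$. Pulling back the product metric along the diffeomorphism of Theorem~\ref{th:split} gives a metric on which $SO(8)\times G_2$ acts effectively and transitively by isometries. This group has dimension $42$. So the standard metric is not the most symmetric one in the sense of \cite{Hsi}. We do not determine here whether $42$ is the maximum.

\subsection{Irreducible spaces}

Distinct irreducible spaces have distinct reduced lists, so no two of them are homotopy equivalent. The only ones that are homotopy equivalent to a reducible symmetric space of compact type are $\Spin(8)$ and $\Gr_{3,5}$. In particular, for $1\le a\le b$, the tensor decomposition \eqref{eq:oo} of $A(\Gr_{2a+1,2b+1})$ is realized by a product of symmetric spaces only when $(a,b)=(1,2)$.

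\subsection{Manifolds with several symmetric structures}

Suppose that the reduced list of $M$ contains $S^7$, $\Spin(7)$ and $G_2/SO(4)$ with multiplicities $r$, $s$ and $t$. By Theorem~\ref{th:main}, the symmetric metrics on the manifold $M$, up to isometry and rescaling of the factors, correspond to the pairs of integers $(i,j)$ with
\[
0\le i\le s,\qquad 0\le j\le t,\qquad i+j\le r .
\]
Here $i$ counts the factors $\Spin(8)$ and $j$ counts the factors $\Gr_{3,5}$. For $r=s=t=1$, we obtain a $36$-dimensional manifold with exactly three symmetric structures:
\[
\Spin(8)\times G_2/SO(4)\ \cong\ \Spin(7)\times S^7\times G_2/SO(4)\ \cong\ \Spin(7)\times\Gr_{3,5}.
\]

\begin{thebibliography}{KOT15}

\bibitem[Ada60]{Ada} J. F. Adams, On the non-existence of elements of Hopf invariant one, {\em Ann. of Math.} 72 (1960), 20--104.

\bibitem[Ara61]{Ara} S. Araki, Cohomology modulo $2$ of the compact exceptional groups $E_6$ and $E_7$, {\em J. Math. Osaka City Univ.} 12 (1961), 43--65.

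\bibitem[BB65]{BB} P. Baum and W. Browder, The cohomology of quotients of classical groups, {\em Topology} 3 (1965), 305--336.

\bibitem[BD80]{BD} R. Body and R. Douglas, Unique factorization of rational homotopy types, {\em Pacific J. Math.} 90 (1980), 21--26.

\bibitem[BH58]{BH} A. Borel and F. Hirzebruch, Characteristic classes and homogeneous spaces I, II, {\em Amer. J. Math.} 80 (1958), 458--538, and 81 (1959), 315--382.

\bibitem[BM13]{BM} A. Berglund and I. Madsen, Homological stability of diffeomorphism groups, {\em Pure Appl. Math. Q.} 9 (2013), 1--48.

\bibitem[Boe98]{Boe} S. Boekholt, Compact Lie groups with isomorphic homotopy groups, {\em J. Lie Theory} 8 (1998), 183--185.

\bibitem[Bor53]{Bor} A. Borel, Sur la cohomologie des espaces fibr\'es principaux et des espaces homog\`enes de groupes de Lie compacts, {\em Ann. of Math.} 57 (1953), 115--207.

\bibitem[Hel78]{Hel} S. Helgason, {\em Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.

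\bibitem[HL82]{HL} R. Harvey and H. B. Lawson, Calibrated geometries, {\em Acta Math.} 148 (1982), 47--157.

\bibitem[Hsi67]{Hsi} W.-Y. Hsiang, The natural metric on $SO(n)/SO(n-2)$ is the most symmetric metric, {\em Bull. Amer. Math. Soc.} 73 (1967), 55--58.

\bibitem[KM63]{KM} M. Kervaire and J. Milnor, Groups of homotopy spheres I, {\em Ann. of Math.} 77 (1963), 504--537.

\bibitem[KOT15]{KOT} S. Kaji, A. Ohsita and S. Theriault, Mod $p$ decompositions of the loop spaces of compact symmetric spaces, {\em Algebr. Geom. Topol.} 15 (2015); arXiv:1409.7958.

\bibitem[Mil58]{Mil} J. Milnor, Some consequences of a theorem of Bott, {\em Ann. of Math.} 68 (1958), 444--449.

\bibitem[Mim67]{Mim} M. Mimura, The homotopy groups of Lie groups of low rank, {\em J. Math. Kyoto Univ.} 6 (1967), 131--176.

\bibitem[MT91]{MT} M. Mimura and H. Toda, {\em Topology of Lie Groups, I and II}, Transl. Math. Monogr. 91, Amer. Math. Soc., 1991.

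\bibitem[Sch68]{Sch} H. Scheerer, Homotopie\"aquivalente kompakte Liesche Gruppen, {\em Topology} 7 (1968), 227--232.

\bibitem[Tak62]{Tak} M. Takeuchi, On Pontrjagin classes of compact symmetric spaces, {\em J. Fac. Sci. Univ. Tokyo Sect. I} 9 (1962), 313--328.

\bibitem[Tod76]{Tod} H. Toda, A note on compact semi-simple Lie groups, {\em Japan. J. Math. (N.S.)} 2 (1976), 355--359.

\bibitem[Wal99]{Wal} C. T. C. Wall, {\em Surgery on Compact Manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[Wil75]{Wil} C. Wilkerson, Genus and cancellation, {\em Topology} 14 (1975), 29--36.

\bibitem[Wol69]{Wol} J. A. Wolf, Symmetric spaces which are real cohomology spheres, {\em J. Differential Geom.} 3 (1969), 59--68.

\bibitem[ZS08]{ZS} J. Zhou and J. Shi, Characteristic classes on Grassmann manifolds, arXiv:0809.0808.

\end{thebibliography}

\end{document}
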